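\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\title{On the cardinalities and automorphisms of Shelah groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\X}{\mathbb{X}}

\begin{document}

\begin{abstract}
We show that a Shelah group of cardinality $\kappa$ exists if and only if $\kappa \nrightarrow [\kappa]^n_{\kappa}$ for some finite $n$. The group can then be taken to be simple and to have only inner automorphisms. In particular there is such a group of cardinality $\aleph_{\omega + 1}$ in ZFC.
\end{abstract}

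\maketitle

\section{Introduction}

For a subset $A$ of a group let $A^{(N)} = \{a_1 \cdots a_N : a_i \in A\}$. An infinite group $G$ is a \emph{Shelah group} if there is a natural number $N$ such that $A^{(N)} = G$ for every $A \subseteq G$ with $|A| = |G|$. This is a uniform strengthening of being a \emph{J\'onsson group}, that is, of having no proper subgroup of full cardinality.

Shelah \cite{She} built such a group of cardinality $\lambda^+$ whenever $2^{\lambda} = \lambda^+$ (see also \cite{Ban}). Po\'or and Rinot \cite{PR} obtained one in ZFC at every successor of a regular cardinal. Their construction needs both a negative partition relation and a strongly unbounded subadditive coloring. For J\'onsson groups the possible cardinalities are understood: Corson \cite{Cor} showed that they are the cardinalities of J\'onsson algebras. A version in which $N$ may depend on $A$ is studied in \cite{COV}.

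A restricted form of this bounded generation drives the construction by Corson and Shelah \cite{CS} of $\kappa$-existentially closed groups with few automorphisms (Brescia \cite{Bre} gives examples with only inner ones). They write a coloring of pairs into a group by small cancellation, so that a word of fixed length in certain distinguished generators takes prescribed values, and this constrains the automorphisms. We show that a coloring can be made to govern arbitrary elements, rather than distinguished ones, and use this to answer the following.

\vspace{.25cm}

\noindent \textbf{Question.} For which cardinals $\kappa$ is there a Shelah group of cardinality $\kappa$, and how few automorphisms can it have?

\vspace{.25cm}

\noindent Recall that $\kappa \nrightarrow [\kappa]^n_{\kappa}$ means that some $c: [\kappa]^n \rightarrow \kappa$ takes every value on $[A]^n$ for each $A \subseteq \kappa$ of cardinality $\kappa$.

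\begin{theorem}\label{main} For an infinite cardinal $\kappa$ the following are equivalent.
\begin{enumerate}
\item[(A)] There is a Shelah group of cardinality $\kappa$.
\item[(B)] $\kappa \nrightarrow [\kappa]^n_{\kappa}$ for some positive integer $n$.
\item[(C)] Every torsion-free group of cardinality less than $\kappa$ embeds in a simple torsion-free Shelah group of cardinality $\kappa$ whose nontrivial endomorphisms are all inner automorphisms.
\end{enumerate}
\end{theorem}

No regularity, cardinal arithmetic or subadditive coloring is assumed. For example, ZFC proves that there is a Shelah group of cardinality $\aleph_{\omega + 1}$; to our knowledge this previously required additional axioms. Theorem \ref{main} comes from a statement which holds at every uncountable cardinal. A group is \emph{complete} if its center is trivial and all its automorphisms are inner.

\begin{theorem}\label{transfer} For each $n \geq 1$ there is a natural number $N$ with the following property. Suppose that $\kappa$ is uncountable, $c: \kappa^n \rightarrow \kappa$ is any function, and $K_0$ is a torsion-free group with $|K_0| < \kappa$. Then there is a torsion-free group $G$ with underlying set $\kappa$ such that
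\begin{enumerate}[(a)]
\item $K_0$ embeds in $G$, and nontrivial elements of $G$ have centralizers of cardinality less than $\kappa$;
\item every $A \subseteq G$ of cardinality $\kappa$ has a conjugate $B$ such that $c''B^n \subseteq B^{(N')}$ for some $1 \leq N' \leq N$;
\item $G$ is complete.
\end{enumerate}
\end{theorem}

As in \cite{She} and \cite{PR}, the group is the union of a chain of malnormal subgroups. Those papers pass from one term of the chain to the next by filtering it and amalgamating along the filtration. We use no filtration. Instead we impose relations on all the new elements in order of length, in the spirit of Ol'shanskii \cite{Ols}, using the iterated small cancellation with rescaling of Delzant and Gromov \cite{DG} and Coulon \cite{Cou1, Cou2}. The resulting $N$ is very large and we do not compute it. Unlike the groups in \cite{CS}, ours are not existentially closed.

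Section \ref{background} collects the tools. In Section \ref{extensionsection} we construct a single step of the chain, and in Section \ref{Theproof} we prove Theorem \ref{transfer}. In Section \ref{size} we check that (B) is necessary and deduce Theorem \ref{main}.

\section{Background lemmas}\label{background}

\begin{notation}
We identify an ordinal with the set of smaller ordinals. We write $A^n$ for the set of $n$-tuples from $A$, $[A]^n$ for the set of $n$-element subsets, and $c''Z$ for the image of $Z$ under $c$.

A subgroup $K \leq \Gamma$ is \emph{malnormal} if $K \cap gKg^{-1} = \{1\}$ for all $g \in \Gamma \setminus K$. This relation is transitive. It implies that the centralizer of a nontrivial element of $K$ lies in $K$ and, if $\Gamma$ is torsion-free, that $\langle y \rangle \cap K = \{1\}$ for $y \notin K$. A function $f: K^m \rightarrow K$ is \emph{equivariant} if $f(g\bar{z}g^{-1}) = gf(\bar{z})g^{-1}$ for all $g \in K$ and $\bar{z} \in K^m$. A word is \emph{positive} if it contains no inverses. We put
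$$P_p(x, \bar{u}) = u_1xu_2x \cdots u_px.$$

A property holds for \emph{almost all} $\bar{u} \in K^p$ if for all but finitely many $u_1$, for all but finitely many $u_2$, \dots, for all but finitely many $u_p$, it holds. If finitely many properties each hold for almost all $\bar{u}$, then any infinite subset of $K$ contains a tuple having all of them.
\end{notation}

\begin{notation}
In a length space $\X$ we write $|p - q|$ for distance and $(p|q)_o$ for the Gromov product. The space is \emph{$\delta$-hyperbolic} if $(p|r)_o \geq \min\{(p|q)_o, (q|r)_o\} - \delta$ for all points. A \emph{segment} $[p, q]$ is a path from $p$ to $q$ of length at most $|p - q| + \delta$. The \emph{overlap} of two segments is
$$\ov([p, q], [p', q']) = \tfrac{1}{2}\big| \, |p - q'| + |q - p'| - |p - p'| - |q - q'| \, \big|.$$
In a tree this is the length of their intersection. It is $1$-Lipschitz in each endpoint, and $\ov([o, p], [o, q]) = (p|q)_o$. We let $Y_r$ denote the \emph{cylinder} of a loxodromic isometry $r$, a standard thickening of the union of its axes \cite{Cou1, Cou2}. It satisfies $Y_{r^{-1}} = Y_r$ and $gY_r = Y_{grg^{-1}}$. All constants implied by $O(\cdot)$ are absolute.
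\end{notation}

The next facts are standard consequences of tree approximation and the stability of quasi-geodesics (see \cite{GH} and \cite{Cou2}).

\begin{lemma}\label{hyperbolic} Let $\X$ be a $\delta$-hyperbolic length space and $L \geq \delta$.
\begin{enumerate}[(a)]
\item Two segments with overlap $\ell$ stay $O(\delta)$-close along subsegments of length $\ell - O(\delta)$. Conversely, if they have subsegments of length $\ell$ whose endpoints are within $d$ of each other, then their overlap is at least $\ell - 2d - O(\delta)$.
\item Let $(p_j)$ be a sequence with $|p_j - p_{j + 1}| \geq 100L$ and $(p_{j - 1}|p_{j + 1})_{p_j} \leq 3L$ for all $j$. For $i < l$ the points $p_i, \ldots, p_l$ lie, in this order, within $O(L)$ of any segment $[p_i, p_l]$. If the sequence is bi-infinite and an isometry $r$ shifts it nontrivially, then $r$ is loxodromic and $Y_r$ lies within $O(L)$ of $\bigcup_j [p_j, p_{j + 1}]$.
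\item For any finite group of isometries there is a point which all its elements move by $O(\delta)$.
\end{enumerate}
\end{lemma}

We use the following form of the small cancellation theorem of Delzant and Gromov \cite{DG}; see \cite[Sections 4--6]{Cou1} and \cite[Section 5]{Cou2}. Neither the space nor the action is required to be proper.

\begin{lemma}\label{smallcanc} There are positive constants $\delta_0, \delta_1, \Delta_0, \rho_0$ for which the following holds. Let $\Gamma$ act by isometries on a $\delta$-hyperbolic length space $\X$ with $\delta \leq \delta_0$, and let $\rho \geq \rho_0$. Let $\mathcal{R} \subseteq \Gamma$ be closed under conjugation and consist of elements of stable translation length at least $10\pi\sinh\rho$. Suppose that the $5\delta$-neighborhoods of $Y_r$ and $Y_{r'}$ meet in a set of diameter at most $\Delta_0$ whenever $r, r' \in \mathcal{R}$ and $\langle r \rangle \neq \langle r' \rangle$.

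Form $\dot{\X}$, with metric $\dot{d}$, by attaching to $\X$ one hyperbolic cone of radius $\rho$ along $Y_r$ for each subgroup $\langle r \rangle$ with $r \in \mathcal{R}$. Let $\bar{\Gamma} = \Gamma/\langle\langle \mathcal{R} \rangle\rangle$ act on $\bar{\X} = \dot{\X}/\langle\langle \mathcal{R} \rangle\rangle$, where distance is the infimum of $\dot{d}$ over lifts. Then
\begin{enumerate}[(a)]
\item $\bar{\X}$ is a $\delta_1$-hyperbolic length space;
\item $\dot{d}(p, gp) \geq \rho/10$ for $p \in \X$ and $1 \neq g \in \langle\langle \mathcal{R} \rangle\rangle$;
\item for $p, q \in \X$ we have $\dot{d}(p, q) \leq |p - q|$, and $|p - q| \leq \pi\sinh(\dot{d}(p, q)/2)$ provided $\dot{d}(p, q) < 2\rho$.
\end{enumerate}
\end{lemma}

We record two consequences, using bars for images in the quotient.
\begin{enumerate}
\item[(d)] If $p, q \in \X$ and $\dot{d}(p, q) \leq \rho/20$ then $|\bar{p} - \bar{q}| = \dot{d}(p, q)$.
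\item[(e)] Suppose the stabilizer of each $Y_r$ is $\langle r \rangle$. If $\bar{g} \neq 1$ then every $\bar{p} \in \bar{\X}$ is within $\frac{1}{2}|\bar{p} - \bar{g}\bar{p}|$ of the image of $\X$.
\end{enumerate}
Here (d) follows from (b) and the triangle inequality. For (e), if $p$ lies in a cone then every lift $g$ of $\bar{g}$ moves this cone to a different one, so a path from $p$ to $gp$ must pass through $\X$.

Our relators will be built from sequences which can be recognized from any short stretch. Let $K$ be torsion-free, $f: K^m \rightarrow K$ equivariant, and $h \geq 20m$ a multiple of $10m$. Call $(y, \bar{z}) \in K \times K^m$ \emph{regular} for $f$ if $y \neq 1$ and $\langle y \rangle \cap \langle \bar{z}, f(\bar{z}) \rangle = \{1\}$. Writing $\bar{z} = (z_0, \ldots, z_{m - 1})$, the \emph{basic sequence} of such a pair is the $h$-periodic sequence $(k_j : j \in \mathbb{Z})$ given for $1 \leq j \leq h$ by
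$$k_j = \begin{cases} y^{j^2} & \text{if } 10 \nmid j, \\ y^{j^2}z_{i \bmod m} & \text{if } j = 10i < h, \\ y^{h^2}f(\bar{z})^{-1} & \text{if } j = h. \end{cases}$$
A \emph{code sequence} is a shift of a basic sequence $(k_j)$ or of its \emph{reverse} $(k_{1 - j}^{-1})$.

\begin{lemma}\label{code} Any $h$ consecutive terms of a code sequence are distinct. If $(k_j)$ and $(k_j')$ are code sequences, $s, t \in K$, and $k_j' = t^{-1}k_js$ for $20m$ consecutive values of $j$, then this holds for all $j$.
\end{lemma}

\begin{proof}
The first statement is immediate from regularity. For the second, let the sequences come from $(y, \bar{z})$ and $(y', \bar{z}')$. Reversing both if necessary, assume that $(k_j)$ is a shift of a basic sequence.

Among nine consecutive positions each sequence has at most one term not given by the first case of the definition. So the given stretch contains three consecutive positions $j, j + 1, j + 2$ at which both sequences are given by the first case. Put $Y = t^{-1}yt$ and compare the quotients $k_{j + 1}k_j^{-1}$ and $k_{j + 2}k_{j + 1}^{-1}$ with their primed versions. We obtain
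$$Y^{2a + 1} = (y')^p, \qquad Y^{2a + 3} = (y')^q,$$
where $k_j$ is term number $a \in [1, h)$ of its basic sequence. The pair $(p, q)$ is $(2b + 1, 2b + 3)$ if $k_j'$ is term number $b \in [1, h)$ of a basic sequence, and has the form $(2b + 3, 2b + 1)$ with $b \geq 1$ if $(k_j')$ is reversed. Since $y'$ has infinite order, $p(2a + 3) = q(2a + 1)$. This excludes the reversed case and gives $a = b$. Thus the two basic sequences are shifted by the same amount modulo $h$.

As $2a + 1$ and $2a + 3$ are coprime, $y' = Y$. Then $(y')^{a^2} = t^{-1}y^{a^2}s$ gives $s = t$. Each $z_i$ appears in any $20m$ consecutive terms, so $\bar{z}' = t^{-1}\bar{z}t$. By equivariance $k_j' = t^{-1}k_jt$ for all $j$.
\end{proof}

\section{Extending a torsion-free group}\label{extensionsection}

The next lemma says that $K$ has an extension in which every new element, with the help of almost any elements of $K$, computes a prescribed function on $K$ by one of two fixed words.

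\begin{lemma}\label{extension} For each $m \geq 1$ there are a natural number $M$ and a nonempty positive word $V(x, \bar{u}, y, \bar{z})$, with $\bar{u}$ of length $200$, such that the following holds. Suppose $K$ is an infinite torsion-free group and $f: K^m \rightarrow K$ is equivariant. Then $K$ is a malnormal subgroup of a torsion-free group $\Gamma$ with $|\Gamma| = |K|$, and there are $T \subseteq \Gamma$ and $a \in \Gamma \setminus K$ such that
\begin{enumerate}[(a)]
\item if $x \in T$ and $(y, \bar{z})$ is regular for $f$, then $V(x, \bar{u}, y, \bar{z}) = f(\bar{z})$ for almost all $\bar{u} \in K^{200}$;
\item if $x \in \Gamma \setminus K$, then either $x \in T$ or $P_M(x, \bar{u}) \in T$ for almost all $\bar{u} \in K^M$;
\item $a \in T$ and $P_M(a, \bar{u}) \in T$ for all $\bar{u} \in K^M$.
\end{enumerate}
\end{lemma}

The proof occupies this section. Let $\delta = \delta_1$ and $W = 20m$. We choose further constants in the following order; none depends on $K$ or $f$.

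\begin{itemize}
\item[$(*)_1$] $L \geq \delta$ is large in terms of $\delta$, as specified in Claim \ref{quotient}.
\item[$(*)_2$] $L_0$ is a large multiple of $WL$, so that the errors $O(WL)$ below are less than $L_0/1000$.
\item[$(*)_3$] For an integer $M \geq 1$ put $L_1 = ML_0$, $L_2 = 200L_1$, $\Delta = 10WL_2$ and $\epsilon = \Delta_0/\Delta$. The product $\epsilon L_1 = \Delta_0/(2000W)$ does not depend on $M$. We may therefore take $M$ so large that
$$\epsilon \leq \tfrac{1}{2}, \qquad \epsilon\delta \leq \delta_0, \qquad \epsilon ML_1/2 \geq \pi\sinh(L_0/2).$$
\item[$(*)_4$] $\rho = \max\{\rho_0, 100L_1\}$, and $h \geq 20m$ is a multiple of $10m$ with $h > 2L_2/L_0$ and $\epsilon hL_0/2 \geq 10\pi\sinh\rho$.
\end{itemize}

The word is
$$V(x, \bar{u}, y, \bar{z}) = Ck_1Ck_2 \cdots Ck_{h - 1}Cy^{h^2}, \qquad C = P_{200}(x, \bar{u}),$$
where $k_1, \ldots, k_{h - 1}$ are the words in $y, \bar{z}$ from the basic sequence. Thus $V = f(\bar{z})$ is the relation $Ck_1 \cdots Ck_h = 1$.

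\begin{definition} A \emph{good action} is an isometric action of a torsion-free group $\Gamma \geq K$ on a $\delta$-hyperbolic length space $\X$ with base point $o$ such that
\begin{enumerate}[(i)]
\item $K$ is the stabilizer of $o$ and is malnormal in $\Gamma$;
\item for any segments $I, J$ only finitely many $g \in \Gamma$ satisfy $\ov(I, gJ) \geq L$.
\end{enumerate}
Write $|g| = |o - go|$. A pair consisting of $C \in \Gamma$ and a code sequence $(k_j)$ is \emph{admissible} if
\begin{enumerate}
\item $L_0 \leq |C| \leq L_2$;
\item $\ov([o, Co], g[o, Co]) \leq |C|/10$ for all $g \neq 1$;
\item $(C^{-1}o|k_jCo)_o \leq 3L$ for all $j$.
\end{enumerate}
\end{definition}

Fix a good action for the next three claims.

\begin{claim}\label{generic} Let $|x| \geq L_0$ and $p \geq 1$. Then $|P_p(x, \bar{u})| \geq p|x|/2$ for almost all $\bar{u}$. If also $|x| \leq L_1$ and $(k_j)$ is a code sequence, then $(P_{200}(x, \bar{u}), (k_j))$ is admissible for almost all $\bar{u}$.
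\end{claim}

\begin{proof}
By (ii), $(x^{-1}o|uxo)_o < L$ for all but finitely many $u \in K$. Require this of each $u_i$. Let $C = P_p(x, \bar{u})$, $g_i = u_1xu_2 \cdots xu_i$ and $S_i = g_i[o, xo]$. The segments $S_1, \ldots, S_p$ form a path from $o$ to $Co$. By Lemma \ref{hyperbolic}(b) they run in order within $O(L)$ of $\sigma = [o, Co]$, and $|C| \geq p(|x| - O(L))$. This proves the first statement.

Now let $p = 200$ and $|x| \leq L_1$. Then $199|x| \leq |C| \leq 200|x|$, so (1) holds. Require also that $(x^{-1}o|k_ju_1xo)_o < L$ for all $j$, which excludes finitely many $u_1$. The products $(x^{-1}o|C^{-1}o)_o$ and $(k_ju_1xo|k_jCo)_o$ are at least $|x| - O(L)$. Hyperbolicity therefore gives $(C^{-1}o|k_jCo)_o \leq L + 2\delta$, which implies (3).

For (2), let $E$ be the finite set of $e \in \Gamma$ with $\ov([o, xo], e[o, xo]) \geq L$. We require, for all $e, e' \in E$, that
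\begin{itemize}
\item[$(\dagger)_1$] $u_le' \neq x^{-1}exu_i$ and $e' \neq xu_lexu_i$ whenever $i \neq l$;
\item[$(\dagger)_2$] $u_ie' \neq x^{-1}exu_i$ for all $i$, if $x^{-1}ex \notin K$.
\end{itemize}
These hold for almost all $\bar{u}$. Indeed, an equality in $(\dagger)_1$ determines the later of $u_i, u_l$ from the earlier. Two distinct solutions of an equality in $(\dagger)_2$ would give a nontrivial element of $K$ commuting with $x^{-1}ex$, contrary to malnormality.

Suppose $\ov(\sigma, g\sigma) > |C|/10$. Then $g$ carries a subsegment of $\sigma$ of length at least $19|x|$ into the $O(L)$-neighborhood of $\sigma$. Take $S_i, S_{i + 1}, S_{i + 2}$ along the middle of this subsegment. All the $S_j$ have the same length up to $\delta$. So there are an index $l$ and a sign $\eta$ such that $gS_{i + \nu}$ and $S_{l + \eta\nu}$ have overlap at least $|x|/2 - O(L)$ for $\nu = 0, 1, 2$. Hence $e_{\nu} = g_{l + \eta\nu}^{-1}gg_{i + \nu}$ lies in $E$. For $\nu = 0, 1$ we compute
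$$\begin{array}{ll}
u_{l + \nu + 1}e_{\nu + 1} = x^{-1}e_{\nu}xu_{i + \nu + 1} & \text{if } \eta = 1, \vspace*{1mm}\\
e_{\nu + 1} = xu_{l - \nu}e_{\nu}xu_{i + \nu + 1} & \text{if } \eta = -1.
\end{array}$$
The indices $l - \nu$ and $i + \nu + 1$ cannot agree for both values of $\nu$. So $(\dagger)_1$ forces $\eta = 1$ and $l = i$. By $(\dagger)_2$ both $x^{-1}e_0x$ and $x^{-1}e_1x$ lie in $K$, and the equation for $\nu = 0$ shows that $e_1 \in K$. Thus $e_1 \in K \cap xKx^{-1} = \{1\}$, and $g = 1$.
\end{proof}

A \emph{line} is a sequence $\Lambda = (G_j : j \in \mathbb{Z})$ in $\Gamma$, together with an admissible pair, such that $G_{j + 1} = G_jCk_{j + 1}$ for all $j$. Its \emph{relator} is $r = G_{j + h}G_j^{-1}$, which is independent of $j$. Translates and shifts of lines are lines. So is the reverse $(G_{-j}C : j \in \mathbb{Z})$, which belongs to $C^{-1}$ and the reversed code sequence, and has relator $r^{-1}$.

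By (1) and (3), Lemma \ref{hyperbolic}(b) applies to the points $G_jo$. In particular $r$ has stable translation length at least $hL_0/2$. Let $\mathcal{R}$ be the set of relators of all lines. It is closed under conjugation.

\begin{claim}\label{overlap} If $r, r' \in \mathcal{R}$ and the $5\delta$-neighborhoods of $Y_r$ and $Y_{r'}$ meet in a set of diameter greater than $\Delta$, then $r' = r^{\pm 1}$. Moreover the stabilizer of $Y_r$ is $\langle r \rangle$.
\end{claim}

\begin{proof}
Let $\Lambda$ and $\Lambda'$ be lines with these relators, and use primes for the data of $\Lambda'$. By Lemma \ref{hyperbolic} both lines run within $O(L)$ of a segment $\sigma$ of length greater than $\Delta$. Reversing $\Lambda'$ if needed, assume they run in the same direction. We show that, after shifting indices, there are $s, t \in K$ with
\begin{equation}\label{same}
G_j' = G_js, \qquad C' = s^{-1}Ct, \qquad k_j' = t^{-1}k_js \qquad \text{for all } j.
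\end{equation}
This statement is symmetric in the two lines, so we may assume $|C| \geq |C'|$.

Identify $\sigma$ with a real interval, and let $b_j$ and $b_i'$ be the projections of $G_jo$ and $G_i'o$ to it. The intervals $I_j = [b_j, b_{j + 1}]$ and $I_i' = [b_i', b_{i + 1}']$ have lengths $|C| + O(L)$ and $|C'| + O(L)$. We work in the middle third of $\sigma$, which contains more than $2W$ of the $I_j$. The element $\tau_j = G_{j + 1}G_j^{-1}$ carries $G_j[o, Co]$ to $G_{j + 1}[o, Co]$. So up to an error $O(L)$ it acts on $I_j$ as translation by $|C|$. We first check the following.

\begin{itemize}
\item[$(\ddagger)$] If $I_j \cap I_i'$ has length at least $|C'|/3$, then $\tau_jG_i' = G_{i'}'$ for some $i'$ with $b_{i'}' - b_i' = |C| + O(L)$. In particular $0 < i' - i < h$.
\end{itemize}

Indeed, the translate of $I_j \cap I_i'$ by $|C|$ meets some $I_{i'}'$ in length at least $|C'|/6 - O(L)$. Hence $\tau_jG_i'[o, C'o]$ and $G_{i'}'[o, C'o]$ have overlap greater than $|C'|/10$, and (2) gives $\tau_jG_i' = G_{i'}'$. Following a point of $I_j \cap I_i'$ under $\tau_j$ gives the estimate on $b_{i'}' - b_i'$. Finally $i' - i \leq 2L_2/L_0 < h$.

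Suppose $|C| \geq \frac{7}{4}|C'|$. Then $I_j$ contains some $b_l'$ at distance at least $|C'|/3$ from both of its ends. Apply $(\ddagger)$ to $I_{l - 1}'$ and $I_l'$, and write $\tau_jG_{l - 1}' = G_{l' - 1}'$. Since $\tau_jG_l'o = G_{l' - 1}'C'o = G_{l'}'o$, we must have $\tau_jG_l' = G_{l'}'$. It follows that $k_l' = k_{l'}'$ with $0 < l' - l < h$, contradicting Lemma \ref{code}.

Thus $|C| < \frac{7}{4}|C'|$. Consequently $i' = i + 1$ in $(\ddagger)$, and $|C| = |C'| + O(L)$. Shift indices so that $I_0 \cap I_0'$ has length at least $|C'|/2 - O(L)$, with $I_0$ near the start of the middle third. By $(*)_2$, $I_j \cap I_j'$ has length at least $|C'|/3$ for $0 \leq j \leq W$. So $\tau_jG_j' = G_{j + 1}'$ for these $j$, which says that $s = G_j^{-1}G_j'$ is constant on this range. Therefore
$$C'k_j' = s^{-1}Ck_js \qquad \text{for } 1 \leq j \leq W.$$
In particular $1 \neq (k_1')^{-1}k_2' = s^{-1}k_1^{-1}k_2s$, so $s \in K$ by malnormality. Put $t = C^{-1}sC'$. Then $t = k_1s(k_1')^{-1} \in K$, and $k_j' = t^{-1}k_js$ for $1 \leq j \leq W$. Lemma \ref{code} extends this to all $j$, and \eqref{same} follows. It gives $r' = r$.

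Now let $g$ stabilize $Y_r$, and apply the above to $\Lambda' = g\Lambda$. Suppose first that $g$ fixes the two ends of $Y_r$. By \eqref{same} there are $l \in \mathbb{Z}$ and $s, t \in K$ with $gG_j = G_{j + l}s$, $C = s^{-1}Ct$ and $k_j = t^{-1}k_{j + l}s$. As $C \notin K$, malnormality gives $s = t = 1$. Then $h$ divides $l$ by Lemma \ref{code}, so $g \in \langle r \rangle$. If $g$ exchanged the ends, we would have $grg^{-1} = r^{-1}$ and $g^2 \in \langle r \rangle$. This forces $g^2 = 1$, which is impossible in a torsion-free group.
\end{proof}

By Claim \ref{overlap}, $(*)_3$ and $(*)_4$, Lemma \ref{smallcanc} applies to $\mathcal{R}$ and the rescaled space $\epsilon\X$, and consequences (d) and (e) are available. We obtain an action of $\bar{\Gamma}$ on a $\delta$-hyperbolic space $\bar{\X}$ with base point $\bar{o}$, and $|\bar{g}| \leq \epsilon|g|$ for all $g \in \Gamma$. In the next proof (b)--(e) refer to Lemma \ref{smallcanc} and these consequences.

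\begin{claim}\label{quotient} $K$ embeds in $\bar{\Gamma}$, and the action of $\bar{\Gamma}$ on $\bar{\X}$ is good.
\end{claim}

\begin{proof}
By (b), $K$ embeds. If $\bar{g}$ fixes $\bar{o}$ then it has a lift $g$ with $\dot{d}(o, go) \leq \rho/20$, and (c) and (d) give $go = o$. So $K$ is the stabilizer of $\bar{o}$.

Suppose $F \leq \bar{\Gamma}$ is finite and nontrivial. By Lemma \ref{hyperbolic}(c) and by (e), there is $p \in \X$ such that $F$ moves $\bar{p}$ by $O(\delta)$. Lift each element of $F$ to one which moves $p$ by $O(\delta)$ in $\dot{\X}$. By (b) these lifts form a subgroup of $\Gamma$ isomorphic to $F$, a contradiction. So $\bar{\Gamma}$ is torsion-free.

Next suppose (ii) fails for segments $I, J$ of $\bar{\X}$. Use Lemma \ref{hyperbolic}(a) and pigeonhole over finite $\delta$-nets of $I$ and $J$. We find infinitely many elements which carry one fixed pair of points of $J$, at distance $L + O(\delta)$, to within $O(\delta)$ of one fixed pair of points of $I$. Multiplying by the inverse of one of them, we get infinitely many $\bar{g}$ which move the latter two points by $O(\delta)$. By (e) the two points are $O(\delta)$-close to the image of $\X$. So there are an absolute constant $\theta$ and $p, q \in \X$ such that
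$$L - \theta\delta \leq \dot{d}(p, q) \leq L + \theta\delta,$$
and infinitely many $\bar{g}$ move $\bar{p}$ and $\bar{q}$ by less than $\theta\delta$. The requirement in $(*)_1$ is that $L$ be a large multiple of $\delta$ with $L/2 \geq \theta\delta + 2\pi\sinh(\theta\delta/2)$.

Lift each such $\bar{g}$ to $g$ with $\dot{d}(p, gp) < \theta\delta$. Then $\dot{d}(q, gq) \leq 2L + 3\theta\delta \leq \rho/20$, so $\dot{d}(q, gq) < \theta\delta$ by (d). By (c), in $\epsilon\X$ the element $g$ moves $p$ and $q$ by at most $\pi\sinh(\theta\delta/2)$, while their distance is at least $L - \theta\delta$. Thus $\ov([p, q], g[p, q])$ is at least $L/2$ in $\epsilon\X$, and at least $L$ in $\X$. This contradicts (ii) for $\Gamma$.

Finally suppose $1 \neq k \in K$ fixes $\bar{g}\bar{o}$. All powers of $k$ fix both $\bar{o}$ and $\bar{g}\bar{o}$, so $|\bar{g}| < L$ by (ii). Take a lift $g$ with $\dot{d}(o, go) < L$. Then $\dot{d}(go, kgo) < 2L$, so $kgo = go$ by (c) and (d). Hence $g \in K$, and $K$ is malnormal in $\bar{\Gamma}$.
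\end{proof}

\begin{proof}[Proof of Lemma \ref{extension}]
Let $\Gamma_0 = K * \langle a \rangle$, with $a$ of infinite order. It acts on the tree $\X_0$ whose vertices are the cosets $gK$ and whose edges join $gK$ to $gaK$. Give the edges length $L_0$ and let $o = K$. The action on edges is free, so this is a good action. Iterating Claim \ref{quotient} gives good actions of groups $\Gamma_{\nu}$ on spaces $\X_{\nu}$ for $\nu < \omega$, with surjections $\Gamma_{\nu} \rightarrow \Gamma_{\nu + 1}$. Write $|\cdot|_{\nu}$ for length in $\Gamma_{\nu}$.

Let $\Gamma$ be the direct limit. It is torsion-free, has cardinality $|K|$, and contains $K$ as a malnormal subgroup. By Lemma \ref{smallcanc}(c) and (d), the inequalities $0 < |a|_{\nu} \leq L_0$ pass from each stage to the next, so $a \notin K$ in $\Gamma$. Let $T$ consist of the images of all $x \in \Gamma_{\nu}$, for $\nu < \omega$, with $L_0 \leq |x|_{\nu} \leq L_1$.

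Part (a) follows from Claim \ref{generic}, since the relator of every admissible pair in $\Gamma_{\nu}$ is trivial in $\Gamma_{\nu + 1}$. Part (c) holds because $|a|_0 = L_0$ and $|P_M(a, \bar{u})|_0 = L_1$.

For (b) let $x \in \Gamma \setminus K$. Lengths shrink by the factor $\epsilon$ at each stage, so there is a least $\nu$ such that $x$ has a preimage in $\Gamma_{\nu}$ of length at most $L_1$. If this length is at least $L_0$, then $x \in T$. Otherwise $\nu > 0$, and $x$ has a preimage $\tilde{x} \in \Gamma_{\nu - 1}$ with $\dot{d}(o, \tilde{x}o) < L_0$ in the coned-off space. By minimality $|\tilde{x}|_{\nu - 1} > L_1$.

Let $P = P_M(\tilde{x}, \bar{u})$. For almost all $\bar{u}$, Claim \ref{generic} and $(*)_3$ give $\epsilon|P|_{\nu - 1} \geq \pi\sinh(L_0/2)$, and so $\dot{d}(o, Po) \geq L_0$ by Lemma \ref{smallcanc}(c). On the other hand $\dot{d}(o, Po) \leq ML_0 = L_1 \leq \rho/20$. By (d) we conclude that $L_0 \leq |P|_{\nu} \leq L_1$, so $P_M(x, \bar{u}) \in T$.
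\end{proof}

\section{Proof of Theorem \ref{transfer}}\label{Theproof}

Fix $n$, and take $M$ and $V$ from Lemma \ref{extension} for $m = n + 4$. Let $N_1$ be the length of $V$. Let $N = N_2 \geq N_1$ be the length of the word obtained from $V$ by substituting $P_M$ for $x$.

Given $\kappa$, $c$ and $K_0$, we enlarge $c$ so that it also records the order of $\kappa$. Define $c^+: \kappa^{n + 2} \rightarrow \kappa$ by
$$c^+(\bar{w}, \xi, \zeta) = \begin{cases} c(\bar{w}) & \text{if } \xi = \zeta, \\ \min\{\xi, \zeta\} & \text{if } \xi \neq \zeta. \end{cases}$$

We need an equivariant version of $c^+$. Let $H$ be an infinite group whose underlying set is an ordinal at most $\kappa$. A \emph{frame} in $H$ is a pair of elements whose common centralizer is trivial. Well-order pairs of ordinals first by maximum and then lexicographically, and call a frame \emph{standard} if it is least among its conjugates. For each frame $(v, v')$ there is a unique $g \in H$ such that $g^{-1}(v, v')g$ is standard. Put
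$$f_H(v, v', \bar{w}) = g \, c^+(g^{-1}\bar{w}g) \, g^{-1} \qquad (\bar{w} \in H^{n + 2}).$$
If $(v, v')$ is not a frame, or the indicated value of $c^+$ is not in $H$, put $f_H(v, v', \bar{w}) = 1$. The function $f_H: H^m \rightarrow H$ is equivariant.

We build a continuous increasing chain $(G_{\beta} : \beta < \kappa)$ of torsion-free groups, each having an ordinal below $\kappa$ as its underlying set. Let $G_0 \cong K_0 * \mathbb{Z}$. Given $G_{\beta}$, apply Lemma \ref{extension} to $G_{\beta}$ and $f_{G_{\beta}}$ to obtain $G_{\beta + 1}$, $T_{\beta}$ and $a_{\beta}$. Since $|G_{\beta}| \leq |G_0| + |\beta| < \kappa$, the construction continues for $\kappa$ steps. The union $G$ is torsion-free and has underlying set $\kappa$. Each $G_{\beta}$ is malnormal in $G$. This proves (a), and shows that $G$ has trivial center. Let $f = f_G$.

\begin{claim}\label{coherence} Suppose $\bar{z} \in G^m$, that $\bar{z}$ and $f(\bar{z})$ lie in $G_{\alpha}$, and that $y \in G_{\beta} \setminus G_{\alpha}$. If $x \in T_{\beta}$ then $V(x, \bar{u}, y, \bar{z}) = f(\bar{z})$ for almost all $\bar{u} \in G_{\beta}^{200}$.
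\end{claim}

\begin{proof}
By malnormality, a pair from $G_{\beta}$ is a frame in $G_{\beta}$ if and only if it is one in $G$. Its standard conjugate in $G$ then lies in $G_{\beta}$, because $G_{\beta}$ is an initial segment of $\kappa$, and by malnormality so does the conjugating element. As $f(\bar{z}) \in G_{\beta}$, it follows that $f_{G_{\beta}}(\bar{z}) = f(\bar{z})$. Since $\langle y \rangle \cap G_{\alpha} = \{1\}$, the pair $(y, \bar{z})$ is regular for $f_{G_{\beta}}$. Now apply Lemma \ref{extension}(a).
\end{proof}

\begin{claim} Part (b) of Theorem \ref{transfer} holds.
\end{claim}

\begin{proof}
Let $|A| = \kappa$. Choose $1 \neq v \in A$, an index $\gamma$ with $v \in G_{\gamma}$, and $v' \in A \setminus G_{\gamma}$. A nontrivial element commuting with $v$ lies in $G_{\gamma}$, and so cannot commute with $v'$. Thus $(v, v')$ is a frame. Pass to a conjugate $B$ of $A$ in which this frame, still denoted $(v, v')$, is standard. For $\bar{w} \in B^n$ the tuple $\bar{z} = (v, v', \bar{w}, v, v)$ lies in $B^m$ and satisfies $f(\bar{z}) = c(\bar{w})$.

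Consider any two tuples $\bar{w}_1, \bar{w}_2 \in B^n$. Choose $\alpha$ such that $G_{\alpha}$ contains the corresponding tuples $\bar{z}_1, \bar{z}_2$ and their values under $f$, and such that $B \cap G_{\alpha}$ is infinite. This is possible because $B$ is uncountable, while an increasing union of finite sets is countable. Take $y \in B \setminus G_{\alpha}$. All the $G_{\beta}$ are smaller than $B$, so there is $\beta$ with $y \in G_{\beta}$ and with some $x \in B \cap (G_{\beta + 1} \setminus G_{\beta})$.

If $x \in T_{\beta}$, choose the parameters $\bar{u}$ in Claim \ref{coherence} from $B \cap G_{\alpha}$. This shows that $c(\bar{w}_1)$ and $c(\bar{w}_2)$ both lie in $B^{(N_1)}$. Otherwise, by Lemma \ref{extension}(b), $P_M(x, \bar{u}') \in T_{\beta}$ for some tuple $\bar{u}'$ from $B \cap G_{\alpha}$. The same argument then puts both values in $B^{(N_2)}$. So we cannot have $c(\bar{w}_1) \notin B^{(N_1)}$ and $c(\bar{w}_2) \notin B^{(N_2)}$. Hence $c''B^n$ is included in one of these two sets.
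\end{proof}

\begin{claim} Every $\pi \in \Aut(G)$ is inner.
\end{claim}

\begin{proof}
We first show that $\pi(f(\bar{z})) = f(\pi\bar{z})$ for all $\bar{z} \in G^m$. Let $G_{\alpha}$ contain $\bar{z}$, $\pi\bar{z}$, $f(\bar{z})$ and $f(\pi\bar{z})$. Choose $y$ with $y, \pi(y) \notin G_{\alpha}$, and then $\alpha'$ with $y, \pi(y) \in G_{\alpha'}$. As $|G_{\alpha'}| < \kappa$, there is $\beta \geq \alpha'$ with $\pi(a_{\beta}) \notin G_{\alpha'}$. Say $\pi(a_{\beta}) \in G_{\gamma + 1} \setminus G_{\gamma}$, so that $\gamma \geq \alpha'$. Note that the infinite group $\langle y \rangle$ and its image under $\pi$ both lie in $G_{\alpha'}$.

We find $x \in T_{\beta}$ with $\pi(x) \in T_{\gamma}$. If $\pi(a_{\beta}) \in T_{\gamma}$, take $x = a_{\beta}$. Otherwise Lemma \ref{extension}(b) gives $\bar{u}' \in \langle y \rangle^M$ with $P_M(\pi(a_{\beta}), \pi\bar{u}') \in T_{\gamma}$, and we take $x = P_M(a_{\beta}, \bar{u}')$. In both cases $x \in T_{\beta}$ by Lemma \ref{extension}(c).

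Applying Claim \ref{coherence} at $\beta$ and at $\gamma$, we can choose $\bar{u} \in \langle y \rangle^{200}$ for which both
$$V(x, \bar{u}, y, \bar{z}) = f(\bar{z}) \quad \text{and} \quad V(\pi(x), \pi\bar{u}, \pi(y), \pi\bar{z}) = f(\pi\bar{z}).$$
Thus $\pi(f(\bar{z})) = f(\pi\bar{z})$.

Now fix a standard frame $(v, v')$; frames exist by the previous proof. Its image under $\pi$ is a frame. After composing $\pi$ with an inner automorphism we may assume the image is standard. Then $\pi(c^+(\bar{w})) = c^+(\pi\bar{w})$ for all $\bar{w}$. In particular $\pi(\min\{\xi, \zeta\}) = \min\{\pi(\xi), \pi(\zeta)\}$ for $\xi \neq \zeta$. So $\pi$ is an order-preserving bijection of $\kappa$, and is the identity.
\end{proof}

This proves (c), and with it Theorem \ref{transfer}.

\section{The size of a Shelah group}\label{size}

The necessity of a partition relation is elementary, and we include the argument for completeness. It allows inverses and shorter products, so Theorem \ref{main} does not depend on which of the usual definitions of a Shelah group is adopted.

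\begin{lemma}\label{necessary} Let $G$ be a group of infinite cardinality $\kappa$, and let $N \geq 1$. Suppose that for each $A \subseteq G$ of cardinality $\kappa$, every element of $G$ is a product of at most $N$ elements of $A \cup A^{-1}$. Then $\kappa \nrightarrow [\kappa]^N_{\kappa}$.
\end{lemma}

\begin{proof}
Order $G$ linearly. Evaluate each word of length at most $N$ in $N$ variables on the increasing enumeration of an $N$-element set. This gives functions $f_1, \ldots, f_t: [G]^N \rightarrow G$ such that $\bigcup_i f_i''[A]^N = G$ whenever $|A| = \kappa$.

Suppose the conclusion fails. Starting from $A_0 = D_0 = G$, we choose decreasing sets $A_i$ and $D_i$ of cardinality $\kappa$ with $f_i''[A_i]^N \cap D_i = \emptyset$. Partition $D_{i - 1}$ into $\kappa$ pieces of cardinality $\kappa$. Color $e \in [A_{i - 1}]^N$ by the piece containing $f_i(e)$, using an arbitrary piece if there is none. Some $A_i \subseteq A_{i - 1}$ of cardinality $\kappa$ omits a color, and we let $D_i$ be that piece. In the end no element of $D_t$ lies in $\bigcup_i f_i''[A_t]^N$, a contradiction.
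\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (C) implies (A), and (A) implies (B) by Lemma \ref{necessary}. Assume (B). By Ramsey's theorem $\kappa$ is uncountable. Regard a witnessing coloring as a function $c: \kappa^n \rightarrow \kappa$, with arbitrary values on tuples having repetitions. Apply Theorem \ref{transfer} to $c$ and the given torsion-free group.

If $A \subseteq G$ has cardinality $\kappa$, then some conjugate $B$ of $A$ satisfies $G = c''B^n \subseteq B^{(N')}$ with $N' \leq N$. Hence $A^{(N')} = G$, and so $A^{(N)} = G$. Thus $G$ is a Shelah group. By Theorem \ref{transfer}(a) each nontrivial conjugacy class has cardinality $\kappa$, so it generates $G$, and $G$ is simple. A nontrivial endomorphism is therefore injective. Its image has cardinality $\kappa$ and so equals $G$. By Theorem \ref{transfer}(c) it is an inner automorphism.
\end{proof}

The relation $\kappa \nrightarrow [\kappa]^2_{\kappa}$ holds at every regular uncountable cardinal with a nonreflecting stationary subset, and in particular at successors of regular cardinals \cite{Tod}. By work of Shelah and Todorcevic it also holds at $\aleph_{\omega + 1}$ (see \cite{Eis}). Since the constant in Theorem \ref{transfer} depends only on $n$, we obtain the following in ZFC.

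\begin{corollary} There is a natural number $N$ with the following property. Suppose $\kappa = \aleph_{\omega + 1}$, or $\kappa$ is regular and uncountable with a nonreflecting stationary subset. Then there is a complete simple torsion-free group $G$ of cardinality $\kappa$ such that $A^{(N)} = G$ for every $A \subseteq G$ of cardinality $\kappa$.
\end{corollary}

\end{document}
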